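\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rmk}{Remark}

\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hf}{\tfrac{1}{2}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\sumflat}{\sideset{}{^\flat}\sum}

\begin{document}

\title[Small fractional moments of prime quadratic twists]{Small fractional moments of prime quadratic twists and elliptic curves of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

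\begin{abstract}
For any newform $f$ with trivial character and any $0<k\le 2$, we find the order of magnitude of the $k$-th absolute moment of $L'(1/2,f\otimes\chi_p)$, on logarithmic average over primes $p$ with root number $-1$. The lower bound is uniform as $k\to0$. It follows that every elliptic curve over $\mathbb Q$ has a twist by $\pm p$ of rank one for a set of primes of positive lower Dirichlet density. The results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

The small moments of a family of $L$-functions describe its typical members, and in the limit they count the members that do not vanish. Rudnick and Soundararajan \cite{RuS} showed how to obtain sharp lower bounds for large moments from a twisted first moment. Chandee and Li \cite{CL} reached the small rational moments of Dirichlet $L$-functions by putting a mollifier into H\"older's inequality. They pointed out that their argument should apply whenever a twisted second moment is known, and that a bound uniform in the exponent would give a positive proportion of non-vanishing. Radziwi\l\l\ and Soundararajan \cite{RaS}, Heap, Radziwi\l\l\ and Soundararajan \cite{HRS}, and Heap and Soundararajan \cite{HS} later gave flexible methods for real exponents, again starting from twisted moments.

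We are interested in a family where the non-vanishing has arithmetic consequences and the twisted moments are not available. Let $f$ be a holomorphic newform of even weight $w$, level $N$ and trivial character, and let $\chi_p=(\frac{\cdot}{p})$ for an odd prime $p\nmid N$. The root number of $f\otimes\chi_p$ is that of $f$ multiplied by $\chi_p(-N)$. When $f$ comes from an elliptic curve $E/\mathbb Q$, the form $f\otimes\chi_p$ comes from the quadratic twist $E^{(p^*)}$, where $p^*=\chi_p(-1)p$.

Silverman conjectured that a positive proportion of primes give a twist $E^{(\pm p)}$ of rank zero, and that a positive proportion give a twist of positive rank (see Conjecture 1.1 of \cite{KL}). This is known for special curves. For positive rank, Monsky \cite{Mo} treated the congruent number curve, and Kriz and Li \cite{KL} treated certain curves with a rational $2$-torsion point. For rank zero, see Ono and Skinner \cite{OS}.

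Much more is known when the twist runs over all discriminants. Bump, Friedberg and Hoffstein \cite{BFH} and Murty and Murty \cite{MM} found infinitely many twists with a simple central zero. Li \cite{Li} evaluated the second moment of the central values, and Kumar, Mallesham, Sharma and Singh \cite{KMSS} that of the derivatives. These second moments save only powers of a logarithm, so they do not admit a mollifier of polynomial length. A proof of Goldfeld's conjecture for elliptic curves has recently been announced \cite{OAI}, but a density statement of this kind gives no information about primes.

Among thinner families, Hoffstein and Luo \cite{HL} found non-zero central values for discriminants with few prime factors, and Hamdar and Sabuncu \cite{HaS} found infinitely many twists of rank one by sums of two squares. For prime conductors, Baluyot and Pratt \cite{BP} proved that $L(1/2,\chi_p)\ne0$ for a positive proportion of $p$, and Gao and Zhao \cite{GZ} proved an analogue for modular central values on GRH. We prove the following.

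Fix a multiple $Q$ of $8N$, and let $\cP$ be the set of primes in a reduced residue class modulo $Q$ on which the root number of $f\otimes\chi_p$ is $-1$. Such classes always exist, since $-N$ is not a square.

\begin{thm}\label{thm:moments}
For $0<k\le2$ and large $X$, we have
$$\sum_{\substack{X<p\le X^2\\ p\in\cP}}\frac{|L'(\hf,f\otimes\chi_p)|^k}{p}\asymp(\log X)^{k(k+1)/2}.$$
In the lower bound, neither the implied constant nor the range of $X$ depends on $k$. Consequently,
$$\sum_{\substack{X<p\le X^2,\ p\in\cP\\ L'(1/2,f\otimes\chi_p)\ne0}}\frac1p\gg1.$$
\end{thm}

The weight $1/p$ can be removed at almost all scales.

\begin{thm}\label{thm:scales}
For every $\eta>0$ there is $c(\eta)>0$ such that
$$\#\{p\le x:\ p\in\cP,\ L'(\hf,f\otimes\chi_p)\ne0\}\ge c(\eta)\frac{x}{\log x}$$
for all $x$ outside a set of upper logarithmic density at most $\eta$.
\end{thm}

Every elliptic curve over $\mathbb Q$ is modular \cite{BCDT}. By Gross and Zagier \cite{GrZ} and Kolyvagin \cite{Ko}, a curve of analytic rank one has rank one and finite Tate--Shafarevich group. We therefore obtain the positive rank half of Silverman's conjecture, with proportion measured by Dirichlet density.

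\begin{cor}
Let $E$ be any elliptic curve over $\mathbb Q$. The primes $p$ for which $E^{(p^*)}$ has analytic rank one, Mordell--Weil rank one and finite Tate--Shafarevich group have positive lower Dirichlet density.
\end{cor}

\begin{rmk}
We do not prove that the lower natural density is positive, that is, we cannot remove the exceptional set in Theorem \ref{thm:scales}. The logarithmic average is essential in our large sieve inequality. We also prove nothing about the rank zero half of the conjecture.
\end{rmk}

As in \cite{CL}, the lower bound comes from a mollified first moment and H\"older's inequality. Two new ingredients take the place of the twisted second moment. The first is a large sieve inequality for prime moduli, which detects the density of the primes without any sieve weights. It is enough for each fixed $0<k<2$, and just fails at $k=0$. The second is a first moment bound for the longest terms of the approximate functional equation that improves on Cauchy's inequality. This supplies the uniformity in $k$.

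In the next section we state these estimates and deduce the theorems from them.

\section{An outline of the proof}\label{sec:outline}

Let $X$ be large, let $\cL=\log X$, and write
$$\av{a}:=\sum_{\substack{X<p\le X^2\\ p\in\cP}}\frac{a(p)}p.$$
The letter $q$ always denotes a prime. Implied constants may depend on $f$, $Q$ and $\epsilon$. We call $n$ \emph{$U$-smooth} if $\log q\le U$ for all $q\mid n$, and \emph{$U$-rough} if $\log q>U$ for all $q\mid n$.

The normalized Hecke eigenvalues satisfy $|\lambda(q)|\le2$, and $|\lambda(q)|<1$ if $q\mid N$. The prime number theorem for $L(s,f\otimes f)$ (see Chapter 5 of \cite{IK}) gives
\begin{equation}\label{eq:PNT}
\sum_{\log q\le U}\frac{\lambda(q)^2}{q}=\log U+C_f+O(U^{-2})\qquad(U\ge1).
\end{equation}
By Shimura \cite{Sh}, the series $\cZ(s)=\sum_j\lambda(j^2)j^{-1-2s}$ continues holomorphically to $\Re s\ge-1/8$ with polynomial growth. Rankin--Selberg theory gives $\cZ(0)>0$.

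For a completely multiplicative function $\chi$, define
$$\ff_q(s,\chi):=1+\frac{\lambda(q)\chi(q)q^{-1/2-s}}{1+\one_{q\nmid N}\,q^{-1-2s}},\qquad \prod_q\ff_q(s,\chi)=:\sum_n\frac{g(n)\chi(n)}{n^{1/2+s}}.$$
Then $g$ is supported on integers $n=rj^2$ with $r$ squarefree and $j\mid r^\infty$, and $|g(n)|\le|\lambda(r)|$. When $\chi(q)=\pm1$, separating even and odd powers of $\chi(q)$ shows that the Euler factor of $L(1/2+s,f\otimes\chi)$ at $q$ is $\ff_q(s,\chi)$ times that of $\cZ(s)$. The functional equation now gives, for $p\in\cP$,
$$L'(\hf,f\otimes\chi_p)=\sum_n\frac{g(n)\chi_p(n)}{\sqrt n}V\Big(\log\frac pn\Big)+O(p^{-2}),$$
where the error comes from the Euler factor at $p$, and
$$V(v)=\frac{2}{2\pi i}\int_{(1)}\Big(\frac{\sqrt N}{2\pi}\Big)^s\frac{\Gamma(w/2+s)}{\Gamma(w/2)}\cZ(s)e^{sv}\frac{ds}{s^2}.$$
Moving the contour to the left or to the right gives
\begin{equation}\label{eq:V}
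V(v)=c_1v+c_0+O(e^{-v/8})\quad(v\ge0),\qquad V(v)\ll\exp(-e^{-v/2})\quad(v\le0),
\end{equation}
with $c_1=2\cZ(0)>0$. Both estimates may be differentiated.

As in \cite{SY} and \cite{Li}, we sort the terms by the distance from $n$ to the conductor. Fix a smooth function $\omega$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $v_0=4\log\log\cL$ and
$$V_1(v)=V(v)\,\omega(v)\,\omega(-v/v_0),\qquad V_H(v)=V(v)\big(\omega(v/H)-\omega(2v/H)\big)$$
for $H=2,4,8,\dots$. Thus $V_1$ is supported in $[-2v_0,2]$, and $V_H$ in $[H/2,2H]$ for $H\ge2$. For every $j\ge0$ and $|\Re s|\le1/(8H)$, we have
\begin{equation}\label{eq:Vtilde}
\widetilde V_H(s):=\int V_H(v)e^{-sv}\,dv\ll_jH^2(1+H|s|)^{-j}.
\end{equation}
Define
$$S_H(u,\chi):=\sum_n\frac{g(n)\chi(n)}{\sqrt n}V_H(u-\log n),\qquad S_H:=S_H(\log p,\chi_p),$$
and define the remainder $S_0$ by
$$L'(\hf,f\otimes\chi_p)=S_0+\sum_{1\le H\le4\cL}S_H.$$
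From now on $H$ is a power of $2$ in $[1,4\cL]$, and we put
$$y=y(H):=\cL/H.$$

Our mollifiers are built from the truncated exponentials of \cite{RaS}. Let $E_\ell(x)=\sum_{i\le\ell}x^i/i!$, which is positive for even $\ell$. Let $I_0=\{2\}$ and $I_j=\{q:2^{j-1}<\log q\le2^j\}$ for $j\ge1$. For real numbers $b(q)$ with $|b(q)|\le2$, and $U=2^J$, set
$$P_j[b]:=\sum_{q\in I_j}\frac{b(q)\chi(q)}{\sqrt q},\qquad \cW_U[b]:=\prod_{0\le j\le J}E_{2(J-j+1)}(P_j[b]).$$
The product is empty if $J<0$. We write $\Omega_U=\cW_U[\lambda]$.

A \emph{weight of scale $U$} is a product $W=\prod_i\cW_{U_i}[b_i]^{\alpha_i}$ of at most three factors, with $U_i\le U$ and $-2\le\alpha_i\le2$. Inside $\av{\,\cdot\,}$ it is evaluated at $\chi=\chi_p$. It imitates $\exp(\sum_q\beta(q)\chi(q)/\sqrt q)$, where
$$\beta(q)=\sum_{i:\ \log q\le U_i}\alpha_ib_i(q).$$
For $j=0,1,2$, put
$$\m_j(W):=\exp\Big(\sum_q\frac{j\lambda(q)\beta(q)+\beta(q)^2/2}{q}\Big).$$
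Let $c=2^{-8}$. By \eqref{eq:PNT}, we have $\m_j(\Omega_{cH}^a)\asymp H^{ja+a^2/2}$.

Finally, let $\X$ be the completely multiplicative function whose values $\X(q)$ are independent and uniformly distributed on $\{\pm1\}$. We say that a polynomial $D(\chi)=\sum_{n\le Z}a_n\chi(n)$ has \emph{length} $Z$.

\begin{prop}\label{prop:LS}
Let $Y\ge3$, $0<h\le\log Y$ and $Z\le Y^2$. For any polynomial $D$ of length $Z$, we have
$$\sum_{Y<p\le Ye^h}\frac{|D(\chi_p)|^2}{p}\ll\Big(1+\frac{Ze^h}{Y}\Big)\E|D(\X)|^2,$$
with an absolute implied constant.
\end{prop}

For bounded $h$ this is a form of Heath-Brown's quadratic large sieve \cite{HB}, for prime moduli and without the factor $(YZ)^\epsilon$. Jiang, Lau and Tang \cite{JLT} have recently removed that factor for general moduli on dyadic intervals. What we need is the case of large $h$, where about $h$ dyadic ranges of primes together cost no more than one.

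\begin{prop}\label{prop:L2}
If $W$ is a weight of scale $cH$, then
$$\av{W}\ll\m_0(W)\qquad\text{and}\qquad\av{S_H^2W}\ll H^3y^{1+\epsilon}\m_2(W).$$
Moreover, $\av{S_0^2}\ll\cL^{-100}$.
\end{prop}

Suppose that $W$ has scale $cH$ and at most two factors. By \eqref{eq:PNT}, we have $\m_2(W\Omega_{cH}^{-1})\m_0(W\Omega_{cH})\asymp\m_1(W)^2/H$. Hence Cauchy's inequality gives
\begin{equation}\label{eq:cauchy}
\av{|S_H|W}\le\av{S_H^2W\Omega_{cH}^{-1}}^{1/2}\av{W\Omega_{cH}}^{1/2}\ll Hy^{1/2+\epsilon}\m_1(W).
\end{equation}
The next proposition lowers the exponent $1/2$.

\begin{prop}\label{prop:L1}
If $W=\Omega_{cH}^a$ with $|a|\le1$, then
$$\av{|S_H|W}\ll Hy^{12/25}\m_1(W).$$
\end{prop}

Now let $0\le k\le2$, let $\delta>0$ be small, and let $H_1$ be the power of $2$ with $\delta\cL\le H_1<2\delta\cL$. The main part of the derivative and its mollifier are
$$A:=\sum_{H>H_1}S_H\qquad\text{and}\qquad M:=\cW_{cH_1}[(k-1)\lambda].$$
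Note that $\m_1(M)\asymp H_1^{(k^2-1)/2}$.

\begin{prop}\label{prop:first}
Let $\delta$ be sufficiently small and $X\ge X_0(\delta)$. For every interval $I=(Y,eY]\subset(X,X^2]$, we have
$$\av{AM\one_I}\gg\m_1(M),$$
where the implied constant does not depend on $\delta$ or $k$.
\end{prop}

These four propositions are proved in \S\ref{sec:LS}, \S\ref{sec:L2}, \S\ref{sec:L1} and \S\ref{sec:first}, respectively.

\begin{proof}[Deduction of Theorems \ref{thm:moments} and \ref{thm:scales}]
For $0<k\le2$, H\"older's inequality and Proposition \ref{prop:L2} give
$$\av{|S_H|^k}\le\av{S_H^2\Omega_{cH}^{k-2}}^{k/2}\av{\Omega_{cH}^k}^{1-k/2}\ll\cL^{k(k+1)/2}y^{-k(k-\epsilon)/2}.$$
Take $\epsilon=k/2$ and sum over $H$, using Minkowski's inequality if $k>1$. This proves the upper bound.

For the lower bound, let $\cU$ be a union of at least $\eta\cL$ disjoint intervals $(Y,eY]\subset(X,X^2]$. We will show, uniformly for $0\le k\le2$ and with the convention $0^0=0$, that
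\begin{equation}\label{eq:goal}
\av{|L'(\hf,f\otimes\chi_p)|^k\one_\cU}\gg_\eta\cL^{k(k+1)/2}.
\end{equation}
Let $\cG$ be the set of primes for which $A\ne0$ and $|S_0+\sum_{H\le H_1}S_H|\le|A|/2$. On $\cG$, the derivative has absolute value at least $|A|/2$. Outside $\cG$ we have, with $\theta=1/100$,
\begin{equation}\label{eq:offG}
|A|\le2|A|^{1-\theta}\Big(|S_0|^\theta+\sum_{H\le H_1}|S_H|^\theta\Big).
\end{equation}

Summing \eqref{eq:cauchy} over $H>H_1$ gives $\av{|A|W}\ll\cL\,\m_1(W)$ for weights of scale $cH_1$ with at most two factors. The constant here does not depend on $\delta$. For $H\le H_1$, take
$$W_2=\Omega_{cH}^{k-1},\qquad W_1=(MW_2^{-\theta})^{1/(1-\theta)}.$$
The coefficient $\beta(q)$ of $W_1$ is $(k-1)\lambda(q)$ for $\log q\le cH$, and $(k-1)\lambda(q)/(1-\theta)$ for $cH<\log q\le cH_1$. Therefore
$$\m_1(W_1)^{1-\theta}\m_1(W_2)^\theta\asymp\m_1(M)\Big(\frac{H_1}{H}\Big)^{\frac{\theta(k-1)^2}{2(1-\theta)}}\le\m_1(M)\,y^{50\theta/99}.$$
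By H\"older's inequality and Proposition \ref{prop:L1},
\begin{equation}\label{eq:junk}
\av{|A|^{1-\theta}|S_H|^\theta M}\le\av{|A|W_1}^{1-\theta}\av{|S_H|W_2}^\theta\ll\cL\,\m_1(M)\,y^{-\theta(\frac{13}{25}-\frac{50}{99})}.
\end{equation}
Since $\frac{13}{25}-\frac{50}{99}>\frac1{100}$, the sum of \eqref{eq:junk} over $H\le H_1$ is $O(\delta^{1/10000}\cL\,\m_1(M))$. The term $S_0$ in \eqref{eq:offG} contributes $o(\cL\,\m_1(M))$, because $\av{|S_0|M}\ll\cL^{-49}$. On the other hand, Proposition \ref{prop:first} gives $\av{AM\one_\cU}\gg\eta\cL\,\m_1(M)$. We fix $\delta$ small in terms of $\eta$ and conclude that
$$\av{|A|M\one_{\cU\cap\cG}}\gg_\eta\cL^{(k^2+1)/2}.$$

Now write $\Omega=\Omega_{cH_1}$. The inequalities of Cauchy and H\"older give
$$\av{|A|M\one_{\cU\cap\cG}}^2\le\av{|A|^k\one_{\cU\cap\cG}}\av{A^2M^2\Omega^{-k}}^{1-k/2}\av{M^2\Omega^{2-k}}^{k/2}.$$
By Proposition \ref{prop:L2}, the last two averages are $O_\eta(\cL^{1+k^2/2})$ and $O_\eta(\cL^{k^2/2})$. This proves \eqref{eq:goal}, and hence Theorem \ref{thm:moments}.

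Let $c'$ be the constant in \eqref{eq:goal} for $k=0$. Call an integer $m$ bad if the sum of $1/p$ over $p\in\cP\cap(e^m,e^{m+1}]$ with non-zero derivative is less than $c'/m$. For a large integer $\cL$, \eqref{eq:goal} shows that $[\cL,2\cL)$ contains fewer than $\eta\cL$ bad integers. So the bad integers have upper density at most $\eta$. If $m$ is not bad and $e^{m+1}\le x<e^{m+2}$, the count in Theorem \ref{thm:scales} is at least $c'e^m/m$. This proves Theorem \ref{thm:scales}.
\end{proof}

\begin{rmk}
If we use \eqref{eq:cauchy} in place of Proposition \ref{prop:L1}, the saving in \eqref{eq:junk} requires $(k-1)^2<1-\theta$. This can be arranged for any fixed $0<k<2$, but not for $k=0$. Any exponent below $1/2$ in Proposition \ref{prop:L1} would serve, and we have not tried to optimize it.
\end{rmk}

\section{The large sieve for prime moduli}\label{sec:LS}

In this section we prove Proposition \ref{prop:LS}. Like Heath-Brown \cite{HB}, we compare a sum over squarefree integers with its dual. We choose the cutoff so that both sums carry the same positive weight and have opposite signs. The dual sum can then be discarded. We write $\sum^\flat$ for a sum over squarefree integers.

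\begin{lemma}\label{lem:kernel}
There is a positive, bounded, decreasing function $\kappa$ on $(0,\infty)$, with $\kappa(x)\ll x^{-3/2}$, which has the following property. For odd primes $p\equiv p'\pmod4$, put
$$\Sigma_{p,p'}(Z)=\sumflat_n\chi_p(n)\chi_{p'}(n)\kappa(n/Z).$$
If $ZZ'=pp'$, then
\begin{equation}\label{eq:reflect}
\frac{\Sigma_{p,p'}(Z)}{\sqrt{pp'}}+\frac{\Sigma_{p,p'}(Z')}{Z'}\ll\Big(1+\frac{Z}{\sqrt{pp'}}\Big)\Big(\one_{p=p'}+\frac{1}{\min(p,p')^2}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Riemann's function $\xi(s)=(s-1)\pi^{-s/2}\Gamma(1+s/2)\zeta(s)$ is the Mellin transform, for all $s$, of
$$\Phi(x)=\sum_{j\ge1}(4\pi^2j^4x^4-6\pi j^2x^2)e^{-\pi j^2x^2}.$$
Each term is positive for $x\ge1$, and $\Phi(1/x)=x\Phi(x)$, so $\Phi>0$. Also $\Gamma(2-z)$ is the Mellin transform of $x^{-2}e^{-1/x}$ for $\Re z<2$. Put
$$G(z)=(2z-1)\Gamma(1+z)\Gamma(2-z).$$
Then $\zeta(2z)G(z)=\pi^z\xi(2z)\Gamma(2-z)=\int_0^\infty t^z\,d\nu(t)$ for $\Re z<2$, where $\nu$ is a positive measure. Define
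$$\kappa(x)=2\int_0^\infty e^{-\pi x^2/t^2}\,d\nu(t).$$
This function is positive, bounded, decreasing and $O(x^{-3/2})$. Its Mellin transform is $\pi^{-z/2}\Gamma(z/2)\zeta(2z)G(z)$ for $0<\Re z<2$. Since $\kappa$ is decreasing and integrable,
\begin{equation}\label{eq:kappasum}
\sum_{n\ge1}\kappa(n/Z)\ll Z\qquad\text{for all }Z>0.
\end{equation}
This proves \eqref{eq:reflect} when $p=p'$.

If $p\ne p'$, then $\psi=\chi_p\chi_{p'}$ is an even primitive real character modulo $r=pp'$. Thus $\Lambda(z)=(r/\pi)^{z/2}\Gamma(z/2)L(z,\psi)$ is entire and equals $\Lambda(1-z)$. We have
$$\sum_{d\mid r}\frac{\mu(d)}{d^{2z}}\sumflat_n\frac{\psi(n)}{n^z}=\frac{L(z,\psi)}{\zeta(2z)},$$
and therefore
$$\Sigma^*(Z):=\sum_{d\mid r}\mu(d)\Sigma_{p,p'}(Z/d^2)=\frac1{2\pi i}\int_{(3/2)}\Lambda(z)G(z)\Big(\frac Z{\sqrt r}\Big)^z\,dz.$$
Move the contour to $\Re z=-1/2$, which crosses no pole, and replace $z$ by $1-z$. As $G(1-z)=-G(z)$, we find that
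$$\frac{\Sigma^*(Z)}{\sqrt r}+\frac{\Sigma^*(Z')}{Z'}=0.$$
Bounding the terms $d>1$ by \eqref{eq:kappasum} gives \eqref{eq:reflect}.
\end{proof}

We turn to the proposition. Since $Z<p^2$, we may replace each $n\le Z$ by its squarefree part. So we assume that $a_n$ is supported on squarefree integers, and then $\E|D(\X)|^2=\sum|a_n|^2$. We also restrict $p$ to one class modulo $4$. For an interval $I$, let
$$\Delta(I,Z)=\max_{\sum|c_p|^2\le1}\ \sumflat_n\kappa(n/Z)\Big|\sum_{p\in I}\frac{c_p\chi_p(n)}{\sqrt p}\Big|^2.$$
This is increasing in $Z$ and subadditive in $I$. By duality, it suffices to show that $\Delta((Y,Ye^h],Z)\ll1+Z_0/Y$, where $Z_0=Ze^h$.

Let $K\ge8$ be a large absolute integer constant. For $0<t\le h$, define
$$\Delta^*(t)=\sup_{Y_1\ge Y}\Delta\big((Y_1,Y_1e^t],\,Z_0e^{-Kt}\big).$$
Cauchy's inequality and \eqref{eq:kappasum} give the crude bound $\Delta^*(t)\ll Z_0$. We claim that
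\begin{equation}\label{eq:recursion}
\Delta^*(t)\ll1+\frac{Z_0}{Y}+\frac{\Delta^*(t/2)}{K},
\end{equation}
with a constant independent of $K$. For large $K$, iterating \eqref{eq:recursion} gives $\Delta^*(t)\ll1+Z_0/Y$. The proposition follows on taking $t=h/K$ and cutting $(Y,Ye^h]$ into $K$ pieces.

To prove \eqref{eq:recursion}, let $I=(Y_1,Y_1e^t]$, and write $p\in I$ as $Y_1e^{tu_p}$ with $0<u_p\le1$. Put
$$Z(x)=Z_0e^{-Ktx},\qquad Z'(x)=Y_1^2/Z(x).$$
Then $Z(x)Z'(x')=pp'$ when $x'=x+(u_p+u_{p'})/K$. Fix a smooth function $\phi\ge0$, supported in $[3/4,1]$, with integral $1$. Apply \eqref{eq:reflect} to $Z(x)$ and $Z'(x')$, multiply by $\phi(x')c_p\overline{c_{p'}}$, integrate over $x$, and sum over $p,p'\in I$. Only $1/2\le x\le1$ contributes. Since $(\sum|c_p|)^2\le Y_1e^t\le Y_1^2$, the right side of \eqref{eq:reflect} gives $O(1+Z_0/Y)$. The second term on the left gives
$$\int\frac{\phi(x')}{Z'(x')}\sumflat_n\kappa\Big(\frac n{Z'(x')}\Big)\Big|\sum_{p\in I}c_p\chi_p(n)\Big|^2dx'\ge0,$$
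and we discard it. Hence
\begin{equation}\label{eq:positivity}
\int_{1/2}^1\sum_{p,p'\in I}\phi\Big(x+\frac{u_p+u_{p'}}K\Big)\frac{c_p\overline{c_{p'}}}{\sqrt{pp'}}\Sigma_{p,p'}(Z(x))\,dx\le O\Big(1+\frac{Z_0}Y\Big).
\end{equation}

Now
$$\phi\Big(x+\frac{u+u'}K\Big)-\phi(x)=\frac{u+u'}{K}\int_0^1\phi'\Big(x+\frac{\tau(u+u')}K\Big)d\tau.$$
By Fourier inversion of $\phi'$, for $u,u'\in[0,1]$ this is a superposition, of total mass $O(1/K)$, of products $\gamma(u)\gamma'(u')$ with $|\gamma|,|\gamma'|\le1$. Replacing the weight in \eqref{eq:positivity} by $\phi(x)$ therefore changes the left side by
$$\ll K^{-1}\Delta(I,Z(1/2))\le2K^{-1}\Delta^*(t/2).$$
After this replacement, and with $c_p$ chosen to attain $\Delta(I,Z(1))$, the left side is at least $\Delta(I,Z(1))$. This proves \eqref{eq:recursion} and Proposition \ref{prop:LS}.

\section{The random model for the weights}\label{sec:weights}

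Proposition \ref{prop:LS} applies to squares of polynomials, while our weights involve real powers. In this section we majorize them by squares. For even $\ell\ge2$ and real $x$, we have
\begin{equation}\label{eq:E}
E_\ell(x)E_\ell(-x)\ge1\qquad\text{and}\qquad|e^{-x}E_\ell(x)-1|\le2^{-\ell}e^{3|x|}.
\end{equation}
The first bound holds because the product is even and has derivative $\frac{x^\ell}{\ell!}(E_\ell(x)-E_\ell(-x))\ge0$ for $x\ge0$. The second follows from $\sum_{i>\ell}|x|^i/i!\le2^{-\ell}e^{2|x|}$.

For a weight $W$ and $R\ge1$, we write
$$\widetilde W=\exp\Big(\sum_q\frac{\beta(q)\X(q)}{\sqrt q}\Big),\qquad F_R(s)=\prod_{\log q\le R}\ff_q(s,\X).$$
Note that $\E\widetilde W\asymp\m_0(W)$ and $F_R(0)>0$. For $\log q\le R$ and $|\Re s|\le1/(8R)$, we have
\begin{equation}\label{eq:local}
\ff_q(s,\X)=1+\lambda(q)\X(q)q^{-1/2-s}+O(q^{-3/2}).
\end{equation}

\begin{lemma}\label{lem:majorant}
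Let $W$ be a weight of scale $U$. There is a polynomial $D$ of length $e^{24U}$, supported on $U$-smooth integers, such that $W(\chi)\le|D(\chi)|^2$ for all real $\chi$, and
$$\E|D(\X)|^2\ll\E\widetilde W,\qquad\E|F_R(s)D(\X)|^2\ll\E\big[|F_R(s)|^2\widetilde W\big]$$
for all $R\ge1$ and $|\Re s|\le1/(8R)$.
\end{lemma}

\begin{proof}
Let $|\alpha|\le2$. For $|x|\le\ell/20$, the second bound in \eqref{eq:E} gives $E_\ell(x)^\alpha\le(1+C_12^{-\ell/2})E_\ell(\alpha x)$ with an absolute constant $C_1$. For $|x|>\ell/20$, we have
$$E_\ell(\pm x)\le(20x/\ell)^\ell e^{\ell/20}\le(22x/\ell)^\ell,$$
and by \eqref{eq:E} the same bound holds for $1/E_\ell(x)$. So the polynomial
$$\Pi(x)=(1+C_12^{-\ell/2})E_\ell(\alpha x)+(22x/\ell)^{2\ell}$$
satisfies, for all real $x$,
$$E_\ell(x)^\alpha\le\Pi(x)\le e^{\alpha x}\big(1+O(2^{-\ell/2}e^{90|x|})\big).$$
Here we used $(22x/\ell)^{2\ell}\le2^{-2\ell}e^{88|x|}$. Being positive on the real line, $\Pi$ is the squared modulus of a complex polynomial of degree $\ell$. Make this replacement in each truncated exponential in $W$, and let $D$ be the resulting product. Since $\sum_{j\le J}2(J-j+1)2^j\le8\cdot2^J$, it has length $e^{24U}$.

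Let $\E'$ denote expectation for the probability measure with density proportional to $\widetilde W$, or to $|F_R(s)|^2\widetilde W$. Under this measure the $\X(q)$ are still independent, and by \eqref{eq:local} they have mean $O(q^{-1/2})$. As $\sum_{q\in I_j}1/q\ll1$, it follows that
\begin{equation}\label{eq:subgauss}
\E'\exp(C|P_j[b]|)\ll_C1.
\end{equation}
Write $U_i=2^{J_i}$. By independence of the blocks $I_j$, the ratio of the two sides in each claimed estimate is at most
$$\prod_j\Big(1+O\Big(\sum_{i:\ J_i\ge j}2^{j-J_i}\Big)\Big)\ll1.\qedhere$$
\end{proof}

\section{The upper bound for $\av{S_H^2W}$}\label{sec:L2}

In this section we prove Proposition \ref{prop:L2}, in a slightly stronger form that we will use again in \S\ref{sec:L1}. Let $D$ be the polynomial attached to $W$ by Lemma \ref{lem:majorant}. Its length is at most $e^{H/8}\le X^{1/2}$. Two applications of Proposition \ref{prop:LS} with $h=\cL/2$ give $\av W\ll\m_0(W)$.

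Define a multiplicative function $\varrho$ by
$$\varrho(rj^2)=\frac{\lambda(r)^2}{\varphi(r)j}\qquad(r\text{ squarefree},\ j\mid r^\infty),$$
and $\varrho(n)=0$ for all other $n$. Since $\sum_{j\mid r^\infty}1/j=r/\varphi(r)$, orthogonality and Cauchy's inequality give
\begin{equation}\label{eq:orth}
\E\Big|\sum_n\frac{g(n)\X(n)}{\sqrt n}z_n\Big|^2\le\sum_n\varrho(n)|z_n|^2
\end{equation}
for any finitely supported sequence $z_n$.

\begin{lemma}\label{lem:window}
For $1\le H\le R$ and any real $t$, the sum of $\varrho(n)$ over the $R$-rough integers $n>1$ with $t<\log n\le t+H$ is $O(H/R)$.
\end{lemma}

\begin{proof}
Write $n=n'n''$, with $n'$ powerful, $n''$ squarefree and $(n',n'')=1$. The sum of $\varrho(n')$ over $R$-rough powerful $n'>1$ is $O(e^{-R})$. This handles $n''=1$, and it remains to bound the sum over $n''>e^R$ for fixed $n'$. The standard upper bound for non-negative multiplicative functions (Theorem III.3.5 in \cite{Ten}) and \eqref{eq:PNT} give, for $x\ge e^R$,
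$$\sumflat_{\substack{n''\le x\\ R\text{-rough}}}n''\varrho(n'')\ll\frac x{\log x}\exp\Big(\sum_{e^R<q\le x}\frac{\lambda(q)^2}q\Big)\ll\frac xR.$$
Summing over $O(H)$ dyadic ranges proves the lemma.
\end{proof}

Let $\cS$ be any set of $H$-rough integers. Let $S_H^\cS$ be the part of $S_H$ in which the $H$-rough part of $n$ lies in $\cS$, and put
$$\sigma_\cS(u)=\sum_{n\in\cS}\varrho(n)\exp\Big(-\frac{|u-\log n|}{4H}\Big).$$

\begin{lemma}\label{lem:L2}
For $Y\ge X$ and a weight $W$ of scale $cH$, we have
$$\sum_{Y<p\le Ye^{H/8}}\frac{|S_H^\cS|^2W}{p}\ll H^3y^\epsilon\,\m_2(W)\max_{0\le u-\log Y\le H/8}\sigma_\cS(u).$$
\end{lemma}

\begin{proof}
We first remove the dependence of the coefficients on $p$. For a smooth function $S$ on an interval of length $H/8$,
$$\max|S|^2\ll\frac1H\int\big(|S(u)|^2+|HS'(u)|^2\big)\,du.$$
Apply this to $u\mapsto S_H^\cS(u,\chi_p)$. The function $HV_H'$ obeys the same support condition as $V_H$, and also satisfies \eqref{eq:Vtilde}. So it suffices to treat $S_H^\cS(u,\chi_p)$ for a fixed $u$.

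The polynomial $S_H^\cS(u,\chi)D(\chi)$ has length at most $Ye^{-H/4}$ if $H\ge2$. If $H=1$, its length is $O(Ye^{2v_0})=O(Yy^\epsilon)$. By Proposition \ref{prop:LS}, our sum is therefore
$$\ll y^\epsilon\,\E|S_H^\cS(u,\X)D(\X)|^2.$$

As in Harper's work on random multiplicative functions \cite{Har}, we condition on the small primes. We have
$$S_H^\cS(u,\X)=\sum_{n\in\cS}\frac{g(n)\X(n)}{\sqrt n}T(u-\log n),\qquad T(v)=\frac1{2\pi i}\int_{(0)}\widetilde V_H(s)F_H(s)e^{sv}\,ds.$$
Moving the contour to $\Re s=\pm1/(8H)$ shows that $|T(v)|\le\Theta e^{-|v|/(8H)}$, where $\Theta$ is the integral of $|\widetilde V_HF_H|$ over these two lines. Both $T$ and $D$ depend only on the primes with $\log q\le H$. Hence \eqref{eq:orth}, applied to the remaining primes, gives
$$\E|S_H^\cS(u,\X)D(\X)|^2\le\sigma_\cS(u)\,\E\big[\Theta^2|D(\X)|^2\big].$$

By \eqref{eq:local}, for $s$ on these lines the factor of $\E[|F_H(s)|^2\widetilde W]$ at $q$ is
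$$1+\frac{\lambda(q)^2+2\lambda(q)\beta(q)+\beta(q)^2/2+O(\min(1,|s|\log q))}{q}+O(q^{-3/2}).$$
Moreover,
\begin{equation}\label{eq:lipschitz}
\sum_{\log q\le H}\frac{\min(1,|s|\log q)}q\ll\log(2+H|s|).
\end{equation}
So Lemma \ref{lem:majorant} gives $\E|F_H(s)D(\X)|^2\ll H\m_2(W)(2+H|s|)^{O(1)}$. By Cauchy's inequality and \eqref{eq:Vtilde}, we obtain $\E[\Theta^2|D(\X)|^2]\ll H^3\m_2(W)$, which proves the lemma.
\end{proof}

When $\cS$ consists of all $H$-rough integers, Lemma \ref{lem:window} with $R=H$ gives $\sigma_\cS(u)\ll1$. Covering $(X,X^2]$ by $O(y)$ intervals proves the bound for $\av{S_H^2W}$.

Finally, up to $O(X^{-2})$ the remainder $S_0$ is a sum of the same shape as $S_1$, with cutoff $V(v)(1-\omega(-v/v_0))$. By \eqref{eq:V}, the terms with $n>p\cL^4$ are $O(X^{-1})$ in total, so we may multiply the cutoff by $\omega(-v/(4\log\cL))$. The new cutoff restricts the sum to $n\le p\cL^8$. By \eqref{eq:V} and the choice of $v_0$, it satisfies \eqref{eq:Vtilde} for $H=1$ with an extra factor $\cL^{-100}$. The argument above, now losing $\cL^8$ in Proposition \ref{prop:LS}, gives $\av{S_0^2}\ll\cL^{-100}$. This proves Proposition \ref{prop:L2}.

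\section{The upper bound for $\av{|S_H|W}$}\label{sec:L1}

In this section we prove Proposition \ref{prop:L1}. By \eqref{eq:cauchy}, we may assume that $y$ is large. In the spirit of Matom\"aki and Radziwi\l\l\ \cite{MR}, we discard a sparse set of $n$ and factor the remaining sum. Each factor is then short enough to be multiplied by a weight of scale much larger than $H$. The gain arises because the first absolute moment of an Euler product is smaller than the square root of its second moment.

Choose powers of two $R$ and $\rho$ with
$$R\asymp\cL y^{-1/20},\qquad\rho\asymp\cL y^{-1/10}.$$
Cover $(X,X^2]$ by $O(\cL/\rho)$ disjoint intervals $I=(Y,Ye^{\rho/2}]$ with $X\le Y\le X^2$. Let $n^\sharp$ denote the $R$-rough part of $n$. For $p\in I$ write $S_H=S'+S''$, where $S'$ contains the terms with
\begin{equation}\label{eq:typical}
Y^{3/4}<n^\sharp\le Ye^{-\rho}.
\end{equation}

\subsection{The sum $S''$}
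We apply Lemma \ref{lem:L2} on subintervals of $I$, with $\cS$ the set of $H$-rough integers that fail \eqref{eq:typical}. Let $0\le u-\log Y\le\rho/2$. By Lemma \ref{lem:window}, the terms with $|u-\log n|\ge\rho$ contribute $\ll e^{-\rho/(4H)}\ll1/y$ to $\sigma_\cS(u)$. For the other terms write $n=mn^\sharp$, so that $H<\log q\le R$ for all $q\mid m$.

If $n^\sharp>Ye^{-\rho}$, then $m\le e^{3\rho}$. For each $m$, the sum over $n^\sharp$ is $O(H/R)$ by Lemma \ref{lem:window}. The sum of $\varrho(m)$ is $O(\rho/H)$ by \eqref{eq:PNT}. So these terms contribute $O(\rho/R)$.

If $n^\sharp\le Y^{3/4}$, then $m>X^{1/8}$. For each $m$ the sum over $n^\sharp$ is $O(1)$, and
$$\sum_{m>X^{1/8}}\varrho(m)\le e^{-\cL/(8R)}\sum_m\varrho(m)m^{1/R}\ll e^{-\cL/(8R)}y^{O(1)}\ll1/y.$$

Thus $\sigma_\cS(u)\ll y^{-1/20}$, and $S''$ satisfies the bound of Proposition \ref{prop:L2} with this extra factor. Arguing as in \eqref{eq:cauchy}, we obtain
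\begin{equation}\label{eq:S2}
\av{|S''|W}\ll Hy^{19/40+\epsilon}\m_1(W).
\end{equation}

\subsection{The sum $S'$}
Every $n$ in $S_H$ satisfies $n\le pe^{2v_0}\le Ye^\rho$. So in $S'$ the $R$-smooth part of $n$ is at most $Y^{1/3}$. Fix a smooth function $\omega_0$ supported in $[-1,1/2]$ and equal to $1$ on $[0,1/3]$. Then
\begin{equation}\label{eq:factor}
S'=\frac1{2\pi}\int\widetilde V_H(it)\,p^{it}B_t(\chi_p)C_t(\chi_p)\,dt,
\end{equation}
where
$$B_t(\chi)=\sum_{m\ R\text{-smooth}}\frac{g(m)\chi(m)}{m^{1/2+it}}\omega_0\Big(\frac{\log m}{\log Y}\Big),\qquad C_t(\chi)=\sum_{\substack{Y^{3/4}<n\le Ye^{-\rho}\\ n\ R\text{-rough}}}\frac{g(n)\chi(n)}{n^{1/2+it}}.$$

Fix $t$, put $\vartheta_q=t\log q$, and let $\Psi=\cW_{c\rho}[b]$ with $b(q)=\lambda(q)\cos\vartheta_q$. By Cauchy's inequality,
\begin{equation}\label{eq:BC}
\Big(\sum_{p\in I}\frac{|B_tC_t|W}p\Big)^2\le\sum_{p\in I}\frac{|B_t|^2W\Psi^{-1}}p\ \sum_{p\in I}\frac{|C_t|^2W\Psi}p.
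\end{equation}
The polynomials attached to $W\Psi^{\pm1}$ by Lemma \ref{lem:majorant} have length at most $e^{\rho/8}$. So Proposition \ref{prop:LS}, with $h=\rho/2$, applies to both sums with $Ze^h\le Y$.

The variable $C_t(\X)$ is independent of the primes with $\log q\le R$. By \eqref{eq:orth} and Lemma \ref{lem:window}, we have $\E|C_t(\X)|^2\ll\cL/R$. Hence the second sum on the right of \eqref{eq:BC} is
$$\ll\frac\cL R\exp\Big(\sum_{\log q\le c\rho}\frac{(\beta+\lambda\cos\vartheta_q)^2}{2q}\Big),$$
where $\lambda=\lambda(q)$, and $\beta=\beta(q)$ is the coefficient of $W$.

By Fourier inversion, $B_t(\X)$ is the integral of $F_R(it+i\tau/\log Y)$ against a fixed Schwartz function of $\tau$. We use Lemma \ref{lem:majorant} and \eqref{eq:local}. As in \eqref{eq:lipschitz}, the shift by $\tau/\log Y$ costs only a factor $(2+|\tau|)^{O(1)}$. The primes with $c\rho<\log q\le R$ contribute a factor $O(R/\rho)$. So the first sum on the right of \eqref{eq:BC} is
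$$\ll\frac R\rho\exp\Big(\sum_{\log q\le c\rho}\frac{\lambda^2+2\lambda\cos\vartheta_q(\beta-\lambda\cos\vartheta_q)+\frac12(\beta-\lambda\cos\vartheta_q)^2}{q}\Big).$$
Multiplying the two bounds, we see that \eqref{eq:BC} is
\begin{equation}\label{eq:BC2}
\ll\frac\cL\rho\exp\Big(\sum_{\log q\le c\rho}\frac{\lambda^2\sin^2\vartheta_q+2\lambda\beta\cos\vartheta_q+\beta^2}q\Big).
\end{equation}

By \eqref{eq:lipschitz}, the primes with $\log q\le H$ contribute a factor $\m_1(W)^2(2+H|t|)^{O(1)}$. For the remaining primes $\beta=0$, and
$$\sum_{H<\log q\le\rho}\frac{\lambda(q)^2\sin^2(t\log q)}q\le\frac12\log\frac\rho H+O(\log(2+|t|)).$$
To see this, bound the terms with $\log q\le2+|t|$ trivially, and apply partial summation with \eqref{eq:PNT} to the rest. Then use that $\int_{u_1}^{u_2}\cos(2tu)\,du/u$ is bounded below by an absolute constant for $0<u_1<u_2$.

Thus \eqref{eq:BC2} is $\ll(\cL/\rho)y^{1/2}\m_1(W)^2(2+H|t|)^{O(1)}$. We take square roots, integrate in \eqref{eq:factor} using \eqref{eq:Vtilde}, and sum over the intervals $I$. This gives
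$$\av{|S'|W}\ll H(\cL/\rho)^{3/2}y^{1/4}\m_1(W)\ll Hy^{2/5}\m_1(W).$$
Since $19/40<12/25$, this and \eqref{eq:S2} prove Proposition \ref{prop:L1}.

\section{The lower bound for $\av{AM}$}\label{sec:first}

In this section we prove Proposition \ref{prop:first}. The off-diagonal terms are handled by the following lemma, whose proof follows Jutila \cite{Ju} and Baluyot and Pratt \cite{BP}.

\begin{lemma}\label{lem:BV}
For fixed $0<\gamma<1$ and $C>0$, we have
$$\sumflat_{\substack{r\le x^{1-\gamma}\\ r\nmid Q}}\frac{d_4(r)}{\sqrt r}\Big|\sum_{\substack{p\le x\\ p\in\cP}}\chi_p(r)\log p\Big|\ll_{\gamma,C}\frac x{(\log x)^C}.$$
\end{lemma}

\begin{proof}
Detect the class $\cP$ by characters $\psi$ modulo $Q$. Each $r$ has an odd prime factor that does not divide $Q$. So $\psi\cdot(\frac{4r}{\cdot})$ is non-principal, its conductor is $\asymp r$, and each primitive character arises in this way $O(1)$ times. We may sum against the von Mangoldt function instead of over primes, at a total cost of $O(x^{1-\gamma/2+\epsilon})$. Consider a dyadic range $r\asymp K$.

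If $K$ is at most a large fixed power of $\log x$, we use the Siegel--Walfisz theorem. For larger $K\le x^{1/10}$, we use Vaughan's mean value theorem (Chapter 28 of \cite{Dav}). It bounds the total of the sums over primes, taken in absolute value over all primitive characters of conductor $O(K)$, by $(x+x^{5/6}K+x^{1/2}K^2)(\log x)^4$. This suffices, as $d_4(r)/\sqrt r\ll K^{-2/5}$.

For $K>x^{1/10}$, apply Vaughan's identity with both parameters equal to $z=x^{\gamma/8}$. By the P\'olya--Vinogradov inequality, the linear sums contribute $O(x^\epsilon Kz^2)$. After separating variables, the bilinear sums have factors of lengths $Z_1,Z_2\gg z$, with $Z_1Z_2\ll x$ and coefficients $O(x^\epsilon)$. For such coefficients, Corollary 2 of \cite{HB} states that
$$\sum_\chi\Big|\sum_{n\le Z}a_n\chi(n)\Big|^2\ll x^\epsilon(K+Z)Z,$$
where $\chi$ runs over the real primitive characters of conductor $O(K)$. By Cauchy's inequality, the bilinear sums contribute
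$$\ll x^{1/2+\epsilon}K^{-1/2}(K+Z_1)^{1/2}(K+Z_2)^{1/2}\ll x^\epsilon\big((Kx)^{1/2}+xz^{-1/2}+xK^{-1/2}\big).$$
Each of these bounds saves a power of $x$.
\end{proof}

The cutoff in $A$ is $V_A(v)=V(v)(1-\omega(v/H_1))$, which vanishes for $v\le H_1$. Put $U=cH_1$. The mollifier $M$ has length $e^{8U}=e^{H_1/32}$, and its coefficient at $n$ is at most $d(n)/\sqrt n$ in absolute value. Hence
$$AM=\sum_{n\le p^{1-\delta/4}}\frac{a(n,\log p)}{\sqrt n}\chi_p(n),$$
where $a(n,u)$ and its derivative in $u$ are $O(\cL d_4(n))$. Write $n=rj^2$ with $r$ squarefree. By partial summation and Lemma \ref{lem:BV}, the terms with $r\nmid Q$ contribute $O_\delta(\cL^{-10})$ to $\av{AM\one_I}$.

For $q\mid Q$, the value $\chi_p(q)$ is constant on $\cP$. Let $\E_Q$ denote expectation conditioned on $\X(q)$ taking this value for each $q\mid Q$. The terms with $r\mid Q$ add up to
\begin{equation}\label{eq:diag}
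\E_Q\Big[M(\X)\sum_n\frac{g(n)\X(n)}{\sqrt n}V_A\Big(\log\frac pn\Big)\Big].
\end{equation}
We have $\av{\one_I}\asymp1/\cL$ and $\m_1(M)\gg\cL^{-1/2}$. So it suffices to show that \eqref{eq:diag} is $\gg\cL\,\m_1(M)$ for each $p\in I$.

By the support of $g$, only $U$-smooth $n=rj^2$ with $r\le X^\delta$ and $j\mid r^\infty$ contribute to \eqref{eq:diag}. By \eqref{eq:V}, we have $V_A(v)=c_1v+c_0+O(X^\delta e^{-v/8})$ for all real $v$. Also $M(\X)\ll X^\delta$, and the sum of $|g(n)|n^{-3/8}$ over these $n$ is $O_\delta(X^\delta)$. Therefore \eqref{eq:diag} equals
\begin{equation}\label{eq:diag2}
(c_1\log p+c_0)\,\E_Q[MF_U(0)]+c_1\,\E_Q[MF_U'(0)]+O_\delta(X^{3\delta-1/8}).
\end{equation}

Let $\E'$ be the expectation obtained from $\E_Q$ by inserting a density proportional to $F_U(0)\widetilde M$. As in \S\ref{sec:weights}, the $\X(q)$ are independent under $\E'$ with mean $O(q^{-1/2})$, and \eqref{eq:subgauss} holds. Write $U=2^J$, $\ell_j=2(J-j+1)$ and $P_j=P_j[(k-1)\lambda]$. Then
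$$M(\X)=\widetilde M\prod_{j\le J}\varpi_j,\qquad\varpi_j=e^{-P_j}E_{\ell_j}(P_j).$$
By \eqref{eq:E}, we have $e^{-2|P_j|}\le\varpi_j\le e^{2|P_j|}$. So \eqref{eq:E} and \eqref{eq:subgauss} give
$$\E'\varpi_j\asymp1,\qquad\E'\varpi_j^2\ll1,\qquad\E'\varpi_j=1+O(2^{-\ell_j}).$$
It follows that
$$\E_Q[MF_U(0)]=\E_Q[\widetilde MF_U(0)]\prod_{j\le J}\E'\varpi_j\asymp\m_1(M).$$
Next,
$$\frac{F_U'}{F_U}(0)=\sum_{j\le J}\sum_{q\in I_j}\Big(-\frac{\lambda(q)\X(q)\log q}{\sqrt q}+O\Big(\frac{\log q}q\Big)\Big).$$
The $j$-th inner sum has mean square $O(4^j)$ under $\E'$. By independence of the blocks and Cauchy's inequality, we obtain
$$\E_Q[MF_U'(0)]\ll\m_1(M)\sum_{j\le J}2^j\ll\delta\cL\,\m_1(M).$$
None of these implied constants depends on $\delta$ or $k$. For small $\delta$ and large $X$, the first term of \eqref{eq:diag2} therefore dominates, and it is $\gg\cL\,\m_1(M)$. This proves Proposition \ref{prop:first}, and completes the proof of Theorems \ref{thm:moments} and \ref{thm:scales}.

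\begin{thebibliography}{99}

\bibitem{BP} S. Baluyot and K. Pratt, \emph{Dirichlet $L$-functions of quadratic characters of prime conductor at the central point}, J. Eur. Math. Soc. 24 (2022), 369--460.

\bibitem{BCDT} C. Breuil, B. Conrad, F. Diamond and R. Taylor, \emph{On the modularity of elliptic curves over $\mathbb Q$: wild $3$-adic exercises}, J. Amer. Math. Soc. 14 (2001), 843--939.

\bibitem{BFH} D. Bump, S. Friedberg and J. Hoffstein, \emph{Nonvanishing theorems for $L$-functions of modular forms and their derivatives}, Invent. Math. 102 (1990), 543--618.

\bibitem{CL} V. Chandee and X. Li, \emph{Lower bounds for small fractional moments of Dirichlet $L$-functions}, Int. Math. Res. Not. (2013), 4349--4381.

\bibitem{Dav} H. Davenport, \emph{Multiplicative number theory}, third edition, Springer, 2000.

\bibitem{GZ} P. Gao and L. Zhao, \emph{Non-vanishing of quadratic twists of modular $L$-functions of prime-related moduli}, arXiv:2205.01824.

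\bibitem{GrZ} B. Gross and D. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. 84 (1986), 225--320.

\bibitem{HaS} M. H. Hamdar and C. Sabuncu, \emph{Ranks of elliptic curves twisted by quadratic forms}, arXiv:2607.13000.

\bibitem{Har} A. J. Harper, \emph{Moments of random multiplicative functions, I}, Forum Math. Pi 8 (2020), e1.

\bibitem{HRS} W. Heap, M. Radziwi\l\l\ and K. Soundararajan, \emph{Sharp upper bounds for fractional moments of the Riemann zeta function}, Q. J. Math. 70 (2019), 1387--1396.

\bibitem{HS} W. Heap and K. Soundararajan, \emph{Lower bounds for moments of zeta and $L$-functions revisited}, Mathematika 68 (2022), 1--14.

\bibitem{HB} D. R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. 72 (1995), 235--275.

\bibitem{HL} J. Hoffstein and W. Luo, \emph{Nonvanishing of $L$-series and the combinatorial sieve}, Math. Res. Lett. 4 (1997), 435--444.

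\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem{JLT} Y. Jiang, Y.-K. Lau and Z. Tang, \emph{The quadratic large sieve on dyadic intervals}, arXiv:2612.48721.

\bibitem{Ju} M. Jutila, \emph{On the mean value of $L(1/2,\chi)$ for real characters}, Analysis 1 (1981), 149--161.

\bibitem{Ko} V. A. Kolyvagin, \emph{Euler systems}, The Grothendieck Festschrift, Vol. II, Birkh\"auser, 1990, 435--483.

\bibitem{KL} D. Kriz and C. Li, \emph{Prime twists of elliptic curves}, Math. Res. Lett. 26 (2019), 1187--1195.

\bibitem{KMSS} S. Kumar, K. Mallesham, P. Sharma and S. K. Singh, \emph{Moments of derivatives of modular $L$-functions}, Q. J. Math. 75 (2024), 715--734.

\bibitem{Li} X. Li, \emph{Moments of quadratic twists of modular $L$-functions}, Invent. Math. 237 (2024), 697--733.

\bibitem{MR} K. Matom\"aki and M. Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. 183 (2016), 1015--1056.

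\bibitem{Mo} P. Monsky, \emph{Mock Heegner points and congruent numbers}, Math. Z. 204 (1990), 45--67.

\bibitem{MM} M. R. Murty and V. K. Murty, \emph{Mean values of derivatives of modular $L$-series}, Ann. of Math. 133 (1991), 447--475.

\bibitem{OS} K. Ono and C. Skinner, \emph{Non-vanishing of quadratic twists of modular $L$-functions}, Invent. Math. 134 (1998), 651--660.

\bibitem{OAI} OpenAI, \emph{Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves}, preprint, September 2026, github.com/openai/math.

\bibitem{RaS} M. Radziwi\l\l\ and K. Soundararajan, \emph{Moments and distribution of central $L$-values of quadratic twists of elliptic curves}, Invent. Math. 202 (2015), 1029--1068.

\bibitem{RuS} Z. Rudnick and K. Soundararajan, \emph{Lower bounds for moments of $L$-functions}, Proc. Natl. Acad. Sci. USA 102 (2005), 6837--6838.

\bibitem{Sh} G. Shimura, \emph{On the holomorphy of certain Dirichlet series}, Proc. London Math. Soc. 31 (1975), 79--98.

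\bibitem{SY} K. Soundararajan and M. P. Young, \emph{The second moment of quadratic twists of modular $L$-functions}, J. Eur. Math. Soc. 12 (2010), 1097--1116.

\bibitem{Ten} G. Tenenbaum, \emph{Introduction to analytic and probabilistic number theory}, third edition, Amer. Math. Soc., 2015.

\end{thebibliography}

\end{document}
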